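\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\title{Formal Degree and Adjoint Conductor without Tameness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand\F{\mathbb F}
\newcommand\Ql{\overline{\mathbb Q}_\ell}
\newcommand\cal{\mathcal}
\newcommand\hG{\widehat G}
\newcommand\hg{\widehat{\mathfrak g}}
\newcommand\rH{\mathrm H}
\newcommand\Ad{\mathrm{Ad}}
\newcommand\act{\mathrm{act}}
\newcommand\Bun{\mathrm{Bun}}
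\newcommand\Hk{\mathrm{Hk}}
\newcommand\Sht{\mathrm{Sht}}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\Pf{\mathrm{Pf}}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\cInd{c-Ind}
\DeclareMathOperator\codim{codim}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Sw{Sw}

\begin{document}

\begin{abstract}
According to Hiraga, Ichino, and Ikeda, the formal degree of a discrete series representation is governed by the adjoint conductor of its $L$-parameter. We prove one of the two resulting inequalities for the Genestier--Lafforgue parameter, uniformly in the group and with no tameness hypothesis. For a split simply connected group over a local function field of odd characteristic, a discrete series representation that contains a geometric character of codimension $c$ has adjoint conductor at most $2c$. This bound is sharp. The same method shows, in every characteristic, that the eigenvalue of a rigid Hecke eigensheaf is cohomologically rigid.
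\end{abstract}

\maketitle

Let $G$ be a semisimple group over a nonarchimedean local field $k$ with residue field $\F_q$ of characteristic $p$. There are two ways to measure a discrete series representation $\pi$ of $G(k)$. Harmonic analysis provides its formal degree. Arithmetic provides the Artin conductor $a(\varphi)$ of $\Ad\circ\varphi$, where $\varphi$ is the $L$-parameter of $\pi$. The formal degree conjecture \cite{HII} relates the two. To state it, fix an additive character $\psi$ of level zero and let $\mu$ be the corresponding Haar measure on $G(k)$.

\begin{conjecture}[Hiraga--Ichino--Ikeda]\label{conj}
If $\pi$ has enhanced parameter $(\varphi,\rho)$ then
\[
\deg(\pi,\mu)=\frac{\dim\rho}{|\pi_0(S_\varphi^\natural)|}\cdot|\gamma(0,\varphi,\Ad,\psi)|.
\]
\end{conjecture}

The right side is $|\varepsilon(0,\varphi,\Ad,\psi)|=q^{a(\varphi)/2}$ times factors that stay bounded as the depth grows. So the substance of the conjecture is that $\deg(\pi,\mu)$ and $q^{a(\varphi)/2}$ have the same size.

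Schwein \cite{Sch} proved the conjecture for regular supercuspidals, and Ohara \cite{Oha} for non-singular ones. It is also known for unipotent representations \cite{FOS}, for classical groups \cite{BP}, and for $\mathrm G_2$ \cite{Tak}; see \cite{AK} for local function fields. These results either read the conductor off an explicit parameter or use a link with general linear groups. Neither route is open for a wild representation of a group such as $\mathrm E_8$.

Such a representation does have a parameter when $k$ has characteristic $p$. Genestier and Lafforgue \cite{GL} attach a semisimple parameter to every $\pi$, and for discrete series it comes from a unique tempered $L$-parameter $\varphi_\pi$ \cite{GHS,LH}. Cotner and Feng \cite{CF} computed its restriction to inertia for Yu's supercuspidals. For simple supercuspidals the conductor is known from Kloosterman sheaves \cite{HNY,XZ}. In general one knows that the depth of $\pi$ bounds the ramification of $\varphi_\pi$, and Gan, Harris, and Sawin \cite{GHS} give criteria for $\varphi_\pi$ to be ramified. To our knowledge there has been no general estimate that ties the conductor to the formal degree. This paper provides one.

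From now on $k=\F_q(\!(t)\!)$ and $G$ is split, simply connected, and almost simple. View $G_m:=G(\F_q[t]/t^m)$ as an algebraic group over $\F_q$. A \emph{geometric character} consists of a smooth connected subgroup $J$ of some $G_m$ and a multiplicative rank-one local system on $J$. Its \emph{codimension} is that of $J$ in $G_m$. It defines a character $\chi$ of the preimage $K_J$ of $J(\F_q)$ in $G(\F_q[\![t]\!])$. Every irreducible representation contains such characters.

\begin{theoremx}\label{thmA}
Suppose that $p$ is odd. If a discrete series representation $\pi$ of $G(k)$ contains a geometric character of codimension $c$, then
\[
a(\varphi_\pi)\le 2c.
\]
\end{theoremx}

Equality holds for the Steinberg representation and for the simple supercuspidal of \cite{HNY}, so the bound is sharp. It is also the bound that Conjecture~\ref{conj} predicts. Indeed, the volume of $K_J$ is about $q^{-c}$, and the Plancherel formula gives $\deg(\pi,\mu)\le\mu(K_J)^{-1}$. This last inequality is an equality when $\pi$ is compactly induced from $\chi$, and in that case Theorem~\ref{thmA} becomes one half of the conjecture, up to a bounded factor.

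\begin{theoremx}\label{thmB}
Suppose that $p$ is odd. Let $\pi=\cInd_K^{G(k)}\tau$ be irreducible, where $K$ is a compact open subgroup containing $K_J$ and $\tau$ contains the geometric character $\chi$. Then
\[
\frac{\dim\tau}{[K:K_J]}\cdot|\gamma(0,\varphi_\pi,\Ad,\psi)|\le 6^{\dim G}\deg(\pi,\mu).
\]
If $J$ is unipotent then $\dfrac{\dim\tau}{[K:K_J]}\cdot|\varepsilon(0,\varphi_\pi,\Ad,\psi)|\le\deg(\pi,\mu)$.
\end{theoremx}

For example, Theorem~\ref{thmB} applies to every epipelagic representation of Reeder and Yu \cite{RY}, including those that exist only for small $p$. For these, $K/K_J$ is the finite stabilizer of a stable functional, and the fraction plays the role of $\dim\rho/|\pi_0(S_\varphi^\natural)|$.

Both theorems come from a global inequality, Theorem~\ref{global}. It says that the tangent space at a global parameter has at most twice the dimension of the stack on which the automorphic form lives. The case of dimension zero has its own history. Yun \cite{Yun1} developed rigid automorphic data as a source of local systems, with the expectation that these local systems are themselves rigid. This has been checked family by family, by computing Euler characteristics \cite{HNY} or by comparing with connections \cite{XZ}. Our method proves it in general.

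\begin{theoremx}\label{thmC}
Let $j:X^\circ\hookrightarrow X$ be a dense affine open subset of a smooth projective connected curve over an algebraically closed field of any characteristic other than $\ell$. Let $\cal E$ be the eigenvalue, on $X^\circ$, of a Hecke eigensheaf for $G$ that is rigid in the sense of Definition~\ref{rigid}. Then $\rH^1(X,j_*\Ad\,\cal E)=0$.
\end{theoremx}

In particular, Yun's generalized Kloosterman sheaves \cite{Yun2} for split groups are cohomologically rigid.

The proofs rest on the first Chern class $\eta$ of the determinant line bundle on $\Bun_G$. As a bundle is modified at more and more points, $\eta$ changes quadratically, and the second difference is the Casimir element times the class of the diagonal. Hence a difference of order $2n$ of $\eta^n$ is a Pfaffian. On the automorphic side, $\eta^n$ acts by zero once $n$ exceeds the dimension of the moduli stack. On the Galois side, the Pfaffian is that of the cup product on the cohomology of the adjoint local system, and it is nonzero until $2n$ exceeds the dimension of that cohomology.

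Several ingredients are due to others. Commutation relations between determinant classes and Hecke operators appear in the work of Liu and Wang \cite{LW} and of Feng, Yun, and Zhang \cite{FYZ} on derivatives of $L$-functions. We prove the form we need in Proposition~\ref{twolegs}. The vanishing of $\eta^n$ uses the cleanness theorem of Sawin and Templier \cite{ST}, which is the only reason that $p$ must be odd. The globalization follows the pattern of \cite{GLo,GHS}.

We do not prove Conjecture~\ref{conj} itself. The reverse inequality remains open, as does the exact constant, and our method does not reach fields of characteristic zero.

Section~\ref{sec:not} fixes notation and Section~\ref{sec:det} establishes the Pfaffian identity. Sections~\ref{sec:aut} and~\ref{sec:gal} evaluate its two sides, and Section~\ref{sec:com} compares them.

\tableofcontents

\section{Notation}\label{sec:not}

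\subsection{Groups and sheaves}
Let $r$ be the rank of $G$, let $R$ be its root system, and let $Z$ be its center. The dual group $\hG$ is adjoint, with simple Lie algebra $\hg$. The measure $\mu$ gives the kernel of $G(\F_q[\![t]\!])\to G_m(\F_q)$ the volume $q^{-m\dim G}$.

Fix a prime $\ell\ne p$ and an isomorphism $\Ql\simeq\mathbb C$, which we use to define weights. Sheaves have coefficients in $\Ql$ and functors are derived, with one exception: for a local system on an open curve, $j_*$ is the underived direct image. For a stack that is not quasi-compact, direct images with compact support are colimits over quasi-compact open substacks. Over an algebraically closed field we omit Tate twists.

\subsection{Parameters}\label{sec:par}
The conductor of an $\ell$-adic representation $W$ of a local Weil group, with inertia subgroup $I_k$, is
\[
a(W):=\dim W-\dim W^{I_k}+\Sw(W).
\]
We view $L$-parameters as $\ell$-adic homomorphisms and write $a(\varphi)=a(\Ad\circ\varphi)$.

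Let $F$ be a global function field. V.~Lafforgue \cite{Laf} decomposes the cusp forms for $G$ over $F$, compatibly with Hecke operators, according to semisimple parameters $\sigma:\mathrm{Gal}(\overline F/F)\to\hG(\Ql)$. The local parametrization $\pi\mapsto\varphi_\pi^{\mathrm{ss}}$ of \cite[Th\'eor\`eme 0.1]{GL} is compatible with parabolic induction, character twists, and class field theory. If $\sigma$ occurs in the isotypic space of a cuspidal representation $\Pi$, then the restriction of $\sigma$ to the Weil group at any place $v$ has semisimplification $\varphi^{\mathrm{ss}}_{\Pi_v}$.

For a discrete series representation $\pi$, there is a unique tempered parameter $\varphi_\pi$ with semisimplification $\varphi_\pi^{\mathrm{ss}}$; see \cite[Theorem 1.2]{GHS} and \cite[Theorem B]{LH}. The representation $\Ad\circ\varphi_\pi$ is \emph{pure}: the $i$th graded piece of its monodromy filtration has weight $i$.

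\begin{lemma}\label{near}
Let $\pi$ be a discrete series representation. Its cuspidal support has a neighborhood in the Bernstein variety with the following property. If $\pi'$ has cuspidal support in this neighborhood and $W$ is pure with semisimplification $\Ad\circ\varphi^{\mathrm{ss}}_{\pi'}$, then $a(W)=a(\varphi_\pi)$.
\end{lemma}

\begin{proof}
For pure $W$, the dimension of $W^{I_k}$ is the number of Frobenius eigenvalues of weight $0$ or $1$ on $(W^{\mathrm{ss}})^{I_k}$. Along a component of the Bernstein variety, the restriction of $\Ad\circ\varphi^{\mathrm{ss}}_{\pi'}$ to inertia is constant, hence so is its Swan conductor, and the Frobenius eigenvalues on its inertia invariants vary continuously. The weights of a pure representation are integers. So for $\pi'$ near $\pi$ they agree with the weights of $\Ad\circ\varphi_\pi$.
\end{proof}

\subsection{Simple supercuspidals}\label{sec:ssc}
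The pro-unipotent radical $\mathrm{Iw}^+$ of an Iwahori subgroup has codimension $(\dim G+r)/2$. An \emph{affine generic character} $\xi$ of $\mathrm{Iw}^+$ is a geometric character that is nontrivial on every simple affine root group. It is nontrivial on the intersection of $\mathrm{Iw}^+$ with the unipotent radical of any proper parabolic subgroup, even after extending the residue field. Extend $\xi$ trivially to $Z(k)=Z(\F_q)$. Then $\pi_\xi:=\cInd_{Z(k)\mathrm{Iw}^+}^{G(k)}\xi$ is irreducible and supercuspidal \cite[Section 9]{GR}.

The representation $\pi_\xi$ is the wild local component of the automorphic representation attached to a Kloosterman sheaf. At the wild point, the adjoint of that sheaf has no inertia invariants and has Swan conductor $r$. This is \cite[Theorem 2]{HNY}, whose restriction on $p$ is removed in \cite{XZ}. Fix such a $\xi$. By local-global compatibility, any $W$ with semisimplification $\Ad\circ\varphi_{\pi_\xi}^{\mathrm{ss}}$ satisfies
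\begin{equation}\label{simplewild}
W^{I_k}=0,\qquad a(W)=\dim G+r.
\end{equation}

\section{The determinant class}\label{sec:det}
In this section $X$ is a smooth projective connected curve over an algebraically closed field in which $\ell$ is invertible. We compute how the determinant class changes under two modifications and deduce the Pfaffian identity.

\subsection{Hecke stacks}
For a finite set $I$, the stack $\Hk_I$ classifies points $(x_i)\in X^I$, two $G$-bundles $\cal P$ and $\cal P'$, and an isomorphism $\cal P\dashrightarrow\cal P'$ away from the \emph{legs} $x_i$. For an ordered partition of $I$ there is a similar stack of chains of modifications, one for each part.

Let $V=\boxtimes_{i\in I}V_i$ be a representation of $\hG^I$. The geometric Satake equivalence gives a complex $\cal S_V$ on each of these stacks. We use the following properties \cite{MV}, \cite[Th\'eor\`eme 1.17]{Laf}.
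\begin{itemize}
\item It is functorial in $V$ and universally locally acyclic over $X^I$.
\item On a stack of chains, it is the tensor product of the complexes pulled back from the links.
\item Forgetting intermediate bundles is proper on supports, and pushes $\cal S_V$ forward to $\cal S_V$.
\item (Fusion.) Its restriction to a diagonal $\Delta_{ij}=\{x_i=x_j\}$ is the complex attached to $V$ with $V_i\boxtimes V_j$ replaced by $V_i\otimes V_j$.
\end{itemize}

Let $\eta\in\rH^2(\Bun_G)$ be the first Chern class of the line bundle $\det R\Gamma(X,\ad\cal P)$. For $A\subseteq I$, the partition $(A,I\setminus A)$ gives chains $\cal P\dashrightarrow\cal P_A\dashrightarrow\cal P'$. Cup product with $\eta(\cal P_A)$ pushes forward to an operator
\[
\eta_A:\cal S_V\to\cal S_V[2]
\]
on $\Hk_I$. By the projection formula, $\eta_A$ can be computed on any finer stack of chains.

We need a second kind of operator. Let $\cal S$ be a complex on a stack over $X^I$, let $\iota$ be the inclusion of the preimage of $\Delta_{ij}$, and let $f$ be an endomorphism of $\iota^*\cal S$. Define
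\[
[f]_{ij}:\cal S\to\iota_*\iota^*\cal S\xrightarrow{\ f\ }\iota_*\iota^*\cal S\to\cal S[2],
\]
where the last arrow is $\cal S$ tensored with the Gysin map of $\Delta_{ij}\subset X^I$. This construction commutes with pullback and with $!$-pushforward over $X^I$. It also commutes with restriction to a smooth subvariety of $X^I$ transverse to $\Delta_{ij}$. By fusion, an invariant tensor $\Omega\in(\hg\otimes\hg)^{\hG}$ acts on $\iota^*\cal S_V$ through $V_i\otimes V_j$, and so defines $[\Omega]_{ij}$.

\subsection{Second differences}

\begin{proposition}\label{twolegs}
There is a nonzero multiple $\Omega\in\hg\otimes\hg$ of the Casimir element such that, for all $I$ and $V$, all $A\subseteq I$, and all distinct $i,j\in I\setminus A$,
\[
\eta_{A\cup\{i,j\}}-\eta_{A\cup\{i\}}-\eta_{A\cup\{j\}}+\eta_A=[\Omega]_{ij}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: two legs.} Let $I=\{1,2\}$ and let $\omega=\eta_{\{1,2\}}-\eta_{\{1\}}-\eta_{\{2\}}+\eta_\emptyset$. Away from the diagonal $\Delta$, the stacks of chains are isomorphic to $\Hk_I$, and $\omega$ is the cup product with the Chern class of an alternating product of four determinants. The change in the determinant under a modification depends only on a formal neighborhood of the leg. So this product is trivial, and $\omega$ vanishes away from $\Delta$.

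Therefore $\omega$ factors through $\iota_*\iota^!\cal S_V[2]$, which is $\iota_*\iota^*\cal S_V$ by local acyclicity. In other words $\omega=[f]_{12}$ for an endomorphism $f$ of $\iota^*\cal S_V=\cal S_{V_1\otimes V_2}$. Since $\Bun_G$ and $X$ are irreducible, the complexes on $\Hk_{\{1\}}$ attached to the irreducible representations are, up to one common shift, distinct simple perverse sheaves. Hence $f\in\End_{\hG}(V_1\otimes V_2)$.

\emph{Step 2: uniqueness.} We claim that $[f]_{12}=0$ implies $f=0$. Restrict to the fiber where $\cal P$ is trivial and push forward to $X^2$. By the decomposition theorem and \cite[Section 6]{MV}, the result is a direct sum of shifted constant sheaves $W^a[-a]$ with $\bigoplus_aW^a=V_1\otimes V_2$. The component of $[f]_{12}$ from $W^a[-a]$ to $W^a[2-a]$ is $f|_{W^a}\otimes[\Delta]$. As $X$ is projective, $[\Delta]\ne0$ in $\rH^2(X^2)$. This proves the claim. Thus $f=f_{V_1,V_2}$ is unique, and consequently natural in $V_1$ and $V_2$.

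\emph{Step 3: any number of legs.} Use the partition of $I$ into $A$, $\{i,j\}$, and the remaining legs. The left side of the proposition is the pushforward of the operator $\omega$ acting on the middle link. So it equals $[f_{V_i,V_j}]_{ij}$, whatever $A$ is.

\emph{Step 4: identification.} Take three legs and add the identities of Step~3 for $(A,i,j)=(\{1\},2,3)$ and $(\emptyset,1,3)$. This gives
\[
\eta_{\{1,2,3\}}-\eta_{\{1,2\}}-\eta_{\{3\}}+\eta_\emptyset=[f_{V_2,V_3}]_{23}+[f_{V_1,V_3}]_{13}.
\]
Restrict to $\Delta_{12}$. The left side becomes the operator $\omega$ for the pair $(V_1\otimes V_2,V_3)$. By Step~2,
\[
f_{V_1\otimes V_2,V_3}=f_{V_1,V_3}+f_{V_2,V_3}
\quad\text{in }\End(V_1\otimes V_2\otimes V_3).
\]
The same holds in the second variable. A natural tensor derivation of the forgetful functor on representations of $\hG$ is an element of $\hg$. Applying this in each variable, we see that $f$ is the action of an element $\Omega\in\hg\otimes\hg$. It is invariant, hence a multiple of the Casimir element.

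\emph{Step 5: nonvanishing.} Let $\lambda\ne0$ be a dominant cocharacter of $G$ and let $V_1=V_2$ have highest weight $\lambda$. Consider the section $s:X^2\to\Hk_{\{1,2\}}$ that modifies the trivial bundle to the bundle induced from $\cal O(x_1+x_2)$ through $\lambda$. It lies in the top stratum, over which both stacks of chains have one-point fibers within the support. So $s^*\cal S_V$ is a shifted local system of rank one, and $s^*\eta_A$ is the Chern class of the determinant of cohomology of
\[
\cal O^{\oplus r}\oplus\bigoplus_{\alpha\in R}\cal O\Bigl(\langle\alpha,\lambda\rangle\sum_{i\in A}x_i\Bigr).
\]
The second difference of the determinant of cohomology is the Deligne pairing, and the Deligne pairing of $\cal O(x_1)$ with $\cal O(x_2)$ is $\cal O(\Delta)$. Hence $s^*\omega=\sum_\alpha\langle\alpha,\lambda\rangle^2[\Delta]\ne0$, and so $\Omega\ne0$.
\end{proof}

\subsection{The Pfaffian}
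For a subset $I'\subseteq I$ with $2n$ elements, put
\[
\Pf_{I'}:=\sum_P\prod_{\{i,j\}\in P}[\Omega]_{ij},
\]
where $P$ runs over the partitions of $I'$ into pairs. The factors of each product commute, because they have even degree and act on different links of a chain.

\begin{corollary}\label{pfaffian}
$\displaystyle\sum_{A\subseteq I'}(-1)^{|A|}\eta_A^n=n!\,\Pf_{I'}$.
\end{corollary}

\begin{proof}
Let $e_i=\eta_{\{i\}}-\eta_\emptyset$. Proposition~\ref{twolegs} and induction on $|A|$ give
\[
\eta_A=\eta_\emptyset+\sum_{i\in A}e_i+\sum_{\{i,j\}\subseteq A}[\Omega]_{ij}.
\]
So $\eta_A^n$ is the sum of all words of length $n$, in these noncommuting letters, whose indices lie in $A$. The alternating sum retains exactly the words that involve every element of $I'$. Each letter involves at most two indices and $|I'|=2n$. Such a word is therefore a product of $n$ operators $[\Omega]_{ij}$ with disjoint pairs of indices.
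\end{proof}

\section{Automorphic side}\label{sec:aut}
In this section we show that the left side of Corollary~\ref{pfaffian} vanishes on the cohomology of shtukas when $n$ is large. The threshold is the dimension of a moduli stack. We assume that $p$ is odd.

\subsection{Global data}\label{sec:data}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, with function field $F$. Let $N$ be an effective divisor and let $X^\circ\subseteq X\setminus N$ be a dense affine open subset. At each place $v$ of $N$, choose a geometric character over the residue field of $v$, of level the multiplicity of $v$ in $N$. We require that \emph{at one place $u$ it is affine generic}.

By Weil restriction and product we obtain a connected subgroup $H$ of $G(\cal O_N)$, viewed as a group over $\F_q$, with a multiplicative local system $\cal L$. Let $\chi$ be the resulting character of $H(\F_q)$. Let $\cal B$ be the stack of $G$-bundles trivialized along $N$, and let $Y=[\cal B/H]$. Then $Y$ is smooth of dimension
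\begin{equation}\label{dimY}
D=(g-1)\dim G+\codim H.
\end{equation}

Let $\act:\cal B\times H\to\cal B\times\cal B$ be the affine morphism $(b,h)\mapsto(b,bh)$, and let $\cal K:=\act_!\cal L$. Sawin and Templier \cite[Section 7]{ST} prove a cleanness theorem for Hecke correspondences, for $p$ odd and $G$ split semisimple. Their hypothesis is that one of the local characters is geometrically supercuspidal, and an affine generic character is. For the trivial modification their theorem says:
\begin{equation}\label{clean}
\text{the natural map $\act_!\cal L\to\act_*\cal L$ is an isomorphism.}
\end{equation}

In the rest of this section we work over $\overline\F_q$.

\subsection{Nilpotence}
The class $\eta$ acts on $\cal K$ through the first projection to $\cal B$.

\begin{proposition}\label{nilp}
If $n>D$ then $\eta^n:\cal K\to\cal K[2n]$ is zero.
\end{proposition}

\begin{proof}
By \eqref{clean}, it is enough to show that the composite $\act_!\cal L\to\act_!\cal L[2n]\to\act_*\cal L[2n]$ vanishes. By adjunction this composite is a morphism $\act^*\act_!\cal L\otimes\cal L^{-1}\to\Ql[2n]$ on $\cal B\times H$.

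Let $\beta:\cal I\to Y$ be the inertia stack. It maps to the quotient of $H$ by conjugation, so it carries a local system $\cal L_{\cal I}$ that is trivial on the unit section. The morphism $\act$ is a base change of the diagonal of $Y$. Since $\cal L$ is multiplicative, base change identifies $\act^*\act_!\cal L\otimes\cal L^{-1}$ with the pullback of $\beta_!\cal L_{\cal I}$. Our morphism is then the pullback of
\[
\beta_!\cal L_{\cal I}\to\Ql\xrightarrow{\ \eta^n\ }\Ql[2n],
\]
where the first arrow is restriction to the unit section. As $Y$ is smooth of dimension $D$,
\[
\Hom(\beta_!\cal L_{\cal I},\Ql[2n])=\rH_c^{2D-2n}(Y,\beta_!\cal L_{\cal I})^*.
\]
It remains to show that $\rH^i_c(Y,\beta_!\cal L_{\cal I})=0$ for $i<0$.

Let $y$ be a geometric point of $Y$. An automorphism of $y$ is unipotent on the fiber at $u$. In any representation of $G$ its characteristic polynomial is constant along $X$, so the automorphism is unipotent. Thus $\Aut(y)$ is a unipotent group, say of dimension $s$. A multiplicative local system on a connected unipotent group is either trivial or acyclic. Hence the stalk $R\Gamma_c(\Aut(y),\cal L_{\cal I})$ of $\beta_!\cal L_{\cal I}$ is concentrated in degree $2s$.

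Stratify a quasi-compact open substack of $Y$ by gerbes over algebraic spaces, with $s$ constant on each stratum. The compactly supported cohomology of the classifying stack of a unipotent group of dimension $s$, with coefficients in a sheaf, lies in degree $-2s$. So on each stratum, the $!$-pushforward of $\beta_!\cal L_{\cal I}$ to the algebraic space is a sheaf in degree zero. A sheaf on an algebraic space has no compactly supported cohomology in negative degrees.
\end{proof}

\subsection{Shtukas}
Let $\Sht_I$ be the stack of shtukas $b\dashrightarrow\Fr^*b$, with $b\in\cal B$ and with legs in $(X^\circ)^I$. Pull $\cal S_V$ back from $\Hk_I$ and let $\cal H_V$ be its $!$-pushforward to $(X^\circ)^I$. The group $H(\F_q)$ acts on $\cal H_V$. Let $\cal H_V^\chi$ be the $\chi$-isotypic summand. For $I=\emptyset$, it is the space of compactly supported automorphic forms of level $N$ that transform by $\chi$. The operators of Section~\ref{sec:det} act on $\cal H_V^\chi$ and satisfy Corollary~\ref{pfaffian}.

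\begin{proposition}\label{autside}
If $n>D$ then $\eta_A^n=0$ on $\cal H_V^\chi$ for every $A\subseteq I$. Consequently $\Pf_{I'}=0$ on $\cal H_V^\chi$ whenever $|I'|=2n$.
\end{proposition}

\begin{proof}
Let $\cal W$ classify legs in $(X^\circ)^I$, a point $b_0\in\cal B$, a modification $b_0\dashrightarrow b_1$ at the legs in $A$, and a modification $b_1'\dashrightarrow\Fr^*b_0$ at the other legs. It carries the tensor product $\cal S$ of the two Satake complexes, and it maps to $\cal B\times\cal B$ by $(b_1,b_1')$. Let $\cal Z$ be its base change along $\act$, which classifies the additional datum of $h\in H$ and an isomorphism $b_1'\simeq b_1h$.

The $!$-pushforward of $\cal S\otimes\cal L$ from $\cal Z$ to $\cal W$ is $\cal S$ tensored with the pullback of $\cal K$, and $\eta(b_1)$ acts through the second factor. By Proposition~\ref{nilp}, $\eta(b_1)^n$ therefore acts by zero on the $!$-pushforward $\cal G$ of $\cal S\otimes\cal L$ from $\cal Z$ to $(X^\circ)^I$.

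We now compute $\cal G$. Let $\Sht'$ be the stack of chains $b\dashrightarrow\tilde b\dashrightarrow\Fr^*b$ for the partition $(A,I\setminus A)$. Map $\Sht'\times H$ to $\cal Z$ by sending a chain and an element $y\in H$ to
\[
b_0=by,\qquad b_1=\tilde by,\qquad b_1'=\tilde b\,\Fr(y),\qquad h=y^{-1}\Fr(y).
\]
By Lang's theorem this map is an $H(\F_q)$-torsor. The pullback of $\cal L$ is constant, with descent datum $\chi^{\pm1}$. Proposition~\ref{nilp} applies to both $\cal L$ and $\cal L^{-1}$, so we may choose the sign. Translations act trivially on the cohomology of the connected group $H$. Hence
\[
\cal G\simeq\cal H_V^\chi\otimes R\Gamma_c(H),
\]
and under this isomorphism $\eta(b_1)$ acts by $\eta_A\otimes1$. Since $R\Gamma_c(H)\ne0$, we get $\eta_A^n=0$. The second statement follows from Corollary~\ref{pfaffian}.
\end{proof}

\section{Galois side}\label{sec:gal}
In this section we evaluate the Pfaffian, first on a local system and then on the part of the cohomology of shtukas that belongs to an elliptic parameter.

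\subsection{Local systems}
Let $j:X^\circ\hookrightarrow X$ be as in Theorem~\ref{thmC}. For a $\hG$-local system $\cal E$ on $X^\circ$, put
\[
h(\cal E):=\dim\rH^1(X,j_*\Ad\,\cal E).
\]
The Casimir element acts on $\Ad\,\cal E\otimes\Ad\,\cal E$, so the operator $\Pf_{I'}$ is defined on the local system $(\Ad\,\cal E)^{\boxtimes I'}$.

\begin{lemma}\label{locsys}
The integer $h(\cal E)$ is even. If $|I'|=2n$ and $\Pf_{I'}$ vanishes on $(\Ad\,\cal E)^{\boxtimes I'}$, then $h(\cal E)<2n$.
\end{lemma}

\begin{proof}
On $\rH^1_c(X^\circ,\Ad\,\cal E^*)$, cup product and contraction with $\Omega$ define an alternating form $\langle\ ,\ \rangle$. The tensor $\Omega$ is nondegenerate. By Poincar\'e duality the radical of the form is the kernel of $\rH^1_c\to\rH^1$, so its rank is $h(\cal E)$.

Let $\theta\in\rH^2(X^\circ\times X^\circ,\Ad\,\cal E\boxtimes\Ad\,\cal E)$ be the Gysin image of $\Omega$. The operator $\Pf_{I'}$ is the image of the class
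\[
\sum_P\prod_{\{i,j\}\in P}\theta_{ij}\in\rH^{2n}\bigl((X^\circ)^{I'},(\Ad\,\cal E)^{\boxtimes I'}\bigr)
\]
under the map induced by $\hg\to\End(\hg)$ in each factor. That map is a split injection, so the class vanishes. Its pairing with an external product of classes $v_i\in\rH^1_c(X^\circ,\Ad\,\cal E^*)$ is $\sum_P\pm\prod\langle v_i,v_j\rangle$. If $h(\cal E)\ge2n$, choose the $v_i$ to form $n$ mutually orthogonal hyperbolic pairs. Then exactly one term is nonzero, a contradiction.
\end{proof}

\subsection{Elliptic parameters}
We return to the setting of Section~\ref{sec:data}. A global parameter $\sigma$ is \emph{elliptic} if its centralizer $S_\sigma$ in $\hG$ is finite. We write $\cal E_\sigma$ for the associated local system, and $h(\sigma)$ for the value of $h$ on its base change to $\overline\F_q$. This number does not change when $X^\circ$ shrinks.

\begin{lemma}\label{pure}
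If $\sigma$ is elliptic then $\Ad\,\cal E_\sigma$ is pure of weight zero.
\end{lemma}

\begin{proof}
The representation $\Ad\circ\sigma$ is semisimple, and each of its irreducible summands is pure of some real weight \cite[Th\'eor\`eme VII.6]{LLaf}. The weights grade the Lie algebra $\hg$. The grading derivation is inner and commutes with $\sigma$, so it is given by an element of $\mathrm{Lie}\,S_\sigma=0$.
\end{proof}

We use three facts about the cohomology sheaves of $\cal H_V^\chi$.

\emph{(i)} They are local systems of finite rank, with an action of the product of $I$ copies of the Weil group of $X^\circ$ that is compatible with fusion. Smoothness is the main theorem of \cite{Xue2}. For finiteness, the target of each constant term morphism of \cite{Xue1} is induced from a representation of a parabolic subgroup of $G(\cal O_N)$ on which the unipotent radical acts trivially. Its $\chi$-isotypic part is zero because of the place $u$. So the cohomology of $\cal H_V^\chi$ is cuspidal, and cuspidal cohomology has finite dimension \cite{Xue1}.

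\emph{(ii)} They satisfy the Eichler--Shimura relations \cite[Proposition 7.1]{Laf}, \cite{Xue2}. On a generalized eigenspace of the unramified Hecke algebra, a Frobenius element at $v$ in the $i$th Weil group has eigenvalues among those of the Satake parameter at $v$ acting on $V_i$.

\emph{(iii)} In degree zero, the generalized eigenspace of the excursion operators attached to an elliptic $\sigma$ is $(\mathfrak A_\sigma\otimes V)^{S_\sigma}$. Here $\mathfrak A_\sigma$ is a finite-dimensional representation of $S_\sigma$ that depends on neither $I$ nor $V$, and the Weil groups act on $V$ through $\sigma$. The identification is functorial in $V$ and compatible with fusion \cite[Proposition 1.2]{LZ}.

\begin{proposition}\label{galside}
Let $\sigma$ be an elliptic parameter that occurs in the cusp forms transforming by $\chi$. Suppose that $|I'|=2n$ and that $\Pf_{I'}$ vanishes on $\cal H_V^\chi$, over $\overline\F_q$, for all $I\supseteq I'$ and all $V$. Then $h(\sigma)<2n$.
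\end{proposition}

\begin{proof}
Take $I=I'\sqcup\{0\}$ and $V_i=\hg$ for $i\in I'$. Choose $V_0$ whose restriction to $S_\sigma$ contains the regular representation.

By (i), only finitely many systems of Hecke eigenvalues occur in the cohomology of $\cal H_V^\chi$. Choose finitely many places that separate the system of $\sigma$ from the others, and remove them from $X^\circ$. The Hecke operators at these places then act on the complex $\cal H_V^\chi$ over $\F_q$. The generalized eigenspace for the system of $\sigma$ is a direct summand $\cal M$. The operators $[\Omega]_{ij}$ commute with Hecke operators, so they preserve $\cal M$.

By (ii) and Lemma~\ref{pure}, every cohomology sheaf $\cal M^a$ of $\cal M$ is a local system that is pure of weight zero. For $b<a$, the geometric group $\mathrm{Ext}^{a-b+1}(\cal M^a,\cal M^b)$ is a cohomology group of the smooth variety $(X^\circ)^I$ with coefficients of weight zero. It has weights at least $a-b+1>0$ by \cite[3.3.5]{Del}. The connecting morphisms of the canonical filtration of $\cal M$ are fixed by Frobenius, so they vanish over $\overline\F_q$. Hence, over $\overline\F_q$,
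\[
\cal M\simeq\bigoplus_a\cal M^a[-a].
\]

On $\Delta_{ij}$, the endomorphism $\Omega$ has no component from $\cal M^a[-a]$ to $\cal M^b[-b]$ for $b>a$. So the operators $[\Omega]_{ij}$ are triangular for this decomposition, and the diagonal blocks of $\Pf_{I'}$ are the Pfaffians of the diagonal blocks. In particular $\Pf_{I'}$ vanishes on the local system $\cal M^0$.

Applying (iii) with $I=\emptyset$ shows that $\mathfrak A_\sigma^{S_\sigma}\ne0$. So $\cal M^0$ has a direct summand isomorphic to $V^{S_\sigma}$, and the endomorphisms $\Omega$ on the diagonals preserve both this summand and a complement. Fix the position of the leg $0$. The summand becomes $((\Ad\,\cal E_\sigma)^{\boxtimes I'}\otimes V_0)^{S_\sigma}$. By the choice of $V_0$ it contains $(\Ad\,\cal E_\sigma)^{\boxtimes I'}$ as a direct summand, again compatibly with $\Omega$. Now apply Lemma~\ref{locsys}.
\end{proof}

\section{Comparison}\label{sec:com}
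We now combine the two sides to get a global inequality, and then pass to the local statements.

\subsection{The global inequality}
Let $a_v(\sigma)$ be the conductor of $\Ad\circ\sigma$ at $v$.

\begin{theorem}\label{global}
In the setting of Section~\ref{sec:data}, with $p$ odd, let $\sigma$ be an elliptic parameter that occurs in the cusp forms transforming by $\chi$. Then
\[
h(\sigma)\le2\dim Y\qquad\text{and}\qquad\sum_v\deg(v)\,a_v(\sigma)\le2\codim H.
\]
\end{theorem}

\begin{proof}
We have $D\ge0$, since otherwise Proposition~\ref{autside} with $n=0$ would show that no nonzero form transforms by $\chi$. Propositions~\ref{autside} and~\ref{galside} with $n=D+1$ give $h(\sigma)<2D+2$. As $h(\sigma)$ is even, $h(\sigma)\le2D$.

Let $h^0$ be the dimension of the space of geometric invariants of $\Ad\,\cal E_\sigma$. The Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{gos}
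2h^0-h(\sigma)=(2-2g)\dim G-\sum_v\deg(v)\,a_v(\sigma).
\end{equation}
The second inequality follows from this and \eqref{dimY}.
\end{proof}

\subsection{Globalization}
To extract a local bound from Theorem~\ref{global} without loss, the conductor must be at least twice the codimension at every auxiliary place. This holds for $\pi_\xi$ by \eqref{simplewild}. It also holds for regular tame characters, which we use to control the Poincar\'e series.

Let $X=\mathbb P^1$, with two rational places $x$ and $u$, and identify $F_x$ with $k$. Let $v$ be a place with residue field $\kappa_v$. A \emph{regular tame character} at $v$ is a character $\chi_v$ of $B_v(\kappa_v)$, for a Borel subgroup $B_v$ of $G_{\kappa_v}$, that factors through a maximal torus and is nontrivial on every coroot. It is geometric, of codimension $|R|/2$ over $\kappa_v$.

\begin{lemma}\label{globalize}
Let $\pi$ be a discrete series representation of $G(k)$ that contains a geometric character $\chi_x$. For every neighborhood of its cuspidal support, there are a finite set $S$ of places other than $x$ and $u$ and a cuspidal automorphic representation $\Pi$ with the following properties.
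\begin{enumerate}
\item $\Pi_x$ contains $\chi_x$ and has cuspidal support in the given neighborhood.
\item $\Pi_u\simeq\pi_\xi$.
\item $\Pi_v$ contains a regular tame character for $v\in S$ and is unramified at all remaining places.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(k)$ act on functions by right translation. Let $\cal C\subset C_c^\infty(G(k))$ consist of the functions that transform by $\chi_x$, have the central character $\omega_\pi$ of $\pi$, and lie in the Bernstein block of $\pi$. These conditions are imposed by a self-adjoint idempotent of the Hecke algebra. So the closure of $\cal C$ in $L^2(G(k))$ contains a nonzero matrix coefficient of $\pi$.

Let $z_1,\dots,z_e$ generate the Bernstein center of the block. They preserve $\cal C$, act boundedly on its closure, and act on the matrix coefficient by scalars $z_i(\pi)$. Given $\epsilon>0$, we can therefore find $f_0\in\cal C$ such that the functions $f_i:=(z_i-z_i(\pi))f_0$ satisfy
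\begin{equation}\label{approx}
\sum_{i=1}^e\|f_i\|^2<\epsilon\|f_0\|^2.
\end{equation}

Let $C$ be the compact subset of $G(\mathbb A_F)$ whose factor is the union of the supports of $f_0,\dots,f_e$ at $x$, is $Z(F_u)\mathrm{Iw}^+$ at $u$, and is $G(\cal O_v)$ elsewhere. The set $G(F)\cap CC^{-1}$ is finite. A noncentral element $\gamma$ of this set has noncentral reduction at almost every place, and an element of $G(\kappa_v)$ lying in every Borel subgroup is central. So we can choose a nonempty finite set $S$ of places of large degree, and Borel subgroups $B_v$ for $v\in S$, such that each noncentral $\gamma$ reduces outside $B_v$ for some $v\in S$.

Choose regular tame characters $\chi_v$ with $\omega_\pi\prod_{v\in S}\chi_v=1$ on $Z(F)=Z(\F_q)$. This is possible because the proportion of characters that are not regular tends to zero as $\kappa_v$ grows.

Let $\phi_i$ be the function on $G(\mathbb A_F)$ with the following factors: $f_i$ at $x$; the character $\xi$ extended by zero at $u$; the inflation of $\chi_v$ extended by zero at $v\in S$; and the indicator function of $G(\cal O_v)$ elsewhere. The Poincar\'e series
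\[
P_i(g)=\sum_{\gamma\in G(F)}\phi_i(\gamma g)
\]
is a cusp form because of its factor at $u$. When we unfold $\|P_i\|^2$, only central $\gamma$ contribute, and each of them contributes $\|\phi_i\|^2$. So $\|P_i\|^2$ is a positive multiple of $\|f_i\|^2$, with the same multiple for all $i$.

Now $P_i=(z_i-z_i(\pi))P_0$ for $i\ge1$. Decompose $P_0$ orthogonally into irreducible cuspidal components. By \eqref{approx}, one of them generates a representation $\Pi$ with $\sum_i|z_i(\Pi_x)-z_i(\pi)|^2<\epsilon$. For small $\epsilon$, this $\Pi$ has the required properties.
\end{proof}

\subsection{Conductor and formal degree}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Apply Lemma~\ref{globalize} with the neighborhood of Lemma~\ref{near}. The characters $\chi_x$, $\xi$, and $\chi_v$ for $v\in S$ form global data as in Section~\ref{sec:data}, with
\[
2\codim H=2c+(\dim G+r)+|R|\sum_{v\in S}\deg(v).
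\]
Let $\sigma$ be a parameter that occurs in the $\chi$-eigenspace of the $\Pi$-isotypic cusp forms. We examine it place by place.

At $u$, \eqref{simplewild} shows that $a_u(\sigma)=\dim G+r$ and that $\Ad\circ\sigma$ has no inertia invariants. In particular $\sigma$ is elliptic.

At $v\in S$, the representation $\Pi_v$ is a subquotient of a principal series induced from an extension of $\chi_v$. Since $\chi_v$ is nontrivial on every coroot, the inertia invariants of $\Ad\circ\sigma$ have dimension at most $r$. So $a_v(\sigma)\ge|R|$.

At $x$, Lemma~\ref{pure} and Deligne's theorem on local monodromy \cite[1.8.4]{Del} show that the restriction of $\Ad\circ\sigma$ to the Weil group is pure. So $a_x(\sigma)=a(\varphi_\pi)$ by Lemma~\ref{near}.

Theorem~\ref{global} now gives $a(\varphi_\pi)\le2c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The formal degree of a compact induction is $\dim\tau/\mu(K)$; see \cite{Sch}. Moreover
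\[
\mu(K_J)=q^{-c}\nu,\qquad\text{where }\nu:=|J(\F_q)|\,q^{-\dim J}.
\]
Since $J$ is connected of rank at most $r$, we have $\nu\le2^r$, and $\nu=1$ if $J$ is unipotent. By Theorem~\ref{thmA},
\[
\frac{\dim\tau}{[K:K_J]}\cdot|\varepsilon(0,\varphi_\pi,\Ad,\psi)|\le\frac{\dim\tau}{[K:K_J]}\cdot q^c=\nu\deg(\pi,\mu).
\]
Finally, $\gamma/\varepsilon=L(1)/L(0)$ is a product of at most $\dim G$ factors $(1-\alpha)/(1-\alpha/q)$. Here $|\alpha|\le1$ because $\varphi_\pi$ is tempered, so each factor has absolute value at most $3$.
\end{proof}

\subsection{Rigidity}
We now work over an algebraically closed field in which $\ell$ is invertible. This subsection uses only Section~\ref{sec:det} and Lemma~\ref{locsys}.

Let $\cal B$ be the stack of $G$-bundles trivialized along a divisor $N$ disjoint from $X^\circ$. The kernel $\cal S_V$ defines a Hecke functor $T_V$ from sheaves on $\cal B$ to sheaves on $\cal B\times(X^\circ)^I$. A \emph{Hecke eigensheaf} with eigenvalue $\cal E$ is a nonzero constructible complex $\cal F$ together with isomorphisms $T_V\cal F\simeq\cal F\boxtimes\cal E_V$ that are functorial in $V$ and compatible with composition and fusion. An eigensheaf for any other level structure pulls back to one on $\cal B$ when $N$ is large.

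\begin{definition}\label{rigid}
For $v$ in $N$, let $\mathbf K_v$ be a connected subgroup of a parahoric subgroup at $v$ that contains the congruence subgroup of level $N$. Let $\Bun_{\mathbf K}$ be the stack of bundles with these level structures. An eigensheaf $\cal F$ on $\cal B$ is \emph{rigid} if, for some such $\mathbf K$, its stalks vanish outside the preimage of a single point $y$ of $\Bun_{\mathbf K}$, and the identity component of $\Aut(y)$ is unipotent.
\end{definition}

The eigensheaves of \cite{HNY} and \cite{Yun2} for split groups are rigid, with $\Aut(y)$ trivial.

\begin{proposition}\label{eigen}
Let $\cal F$ be a Hecke eigensheaf with eigenvalue $\cal E$. If $\eta^n:\cal F\to\cal F[2n]$ is zero, then $h(\cal E)<2n$.
\end{proposition}

\begin{proof}
Let $|I|=2n$ and $V=\hg^{\boxtimes I}$. For $A\subseteq I$, compute $T_V\cal F$ by applying first the Hecke functors with legs in $A$ and then the others. The intermediate result is $\cal F\boxtimes(\Ad\,\cal E)^{\boxtimes A}$, and $\eta_A$ is induced by the action of $\eta$ on its first factor. So $\eta_A^n=0$ for every $A$. By Corollary~\ref{pfaffian}, $\Pf_I$ vanishes on $\cal F\boxtimes(\Ad\,\cal E)^{\boxtimes I}$, where it acts through the second factor. Take a nonzero stalk of $\cal F$ and apply Lemma~\ref{locsys}.
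\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\cal Y\subset\cal B$ be the preimage of $y$. It is locally closed, and $\cal F$ is the extension by zero of its restriction to $\cal Y$. Let $\mathsf K$ be the quotient of $\prod_v\mathbf K_v$ by a sufficiently deep normal congruence subgroup. This is a connected linear algebraic group, and $\cal Y$ is the quotient of $\mathsf K$ by a group whose identity component is unipotent. So $\rH^2(\cal Y)$ injects into $\rH^2(\mathsf K)$.

The Picard group of $\mathsf K$ is finite, so $\eta$ vanishes on $\mathsf K$, and hence on $\cal Y$. Thus $\eta$ acts by zero on $\cal F$. Proposition~\ref{eigen} gives $h(\cal E)<2$, and $h(\cal E)$ is even.
\end{proof}

By \eqref{gos}, Theorem~\ref{thmC} determines the total conductor of a rigid eigenvalue from its global invariants: it equals $(2-2g)\dim G-2h^0$.

\end{document}
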